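\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\calk}{\mathcal{K}}

\begin{document}

\title[Hyperbolic volume in unitary Chern-Simons theory]
{Hyperbolic Volume and the Large $k$ Limit of Unitary Chern-Simons Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed aspherical three-manifolds whose $SU(2)$ Chern-Simons
partition function is nonzero and exponentially small along two arithmetic
progressions of levels. At these levels every term of the stationary phase
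expansion cancels, although the partition function does not. We determine the
leading asymptotics of what remains, and show that its rate of decay is given by
the volume of a hyperbolic tetrahedron.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The stationary phase expansion}

Let $M$ be a closed oriented three-manifold. We write $Z(M,k)$ for its $SU(2)$
Chern-Simons partition function at level $k$, which was introduced by Witten
\cite{W} and constructed by Reshetikhin and Turaev \cite{RT}. Put $r=k+2$.
Stationary phase, applied formally to the path integral, predicts an expansion
\begin{equation}\label{aec}
Z(M,k)\sim\sum_c e^{2\pi i r c}\,\Phi_c(r).
\end{equation}
Here $c$ runs over the Chern-Simons invariants of the flat $SU(2)$ connections,
and $\Phi_c$ is a formal series in decreasing powers of $r$. At a nondegenerate
connection the first coefficient is expressed through Reidemeister torsion and
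spectral flow \cite{W,FG}. For a mapping torus, Jeffrey \cite{J2} compares these
quantities with the fixed point data of a symplectic diffeomorphism of the moduli
space of the fibre.

Expansions of this kind have been proved for lens spaces and torus bundles
\cite{J1}, for finite order mapping tori \cite{An}, for many surgeries on the
figure eight knot \cite{CM}, and for Seifert homology spheres \cite{AHLMSS}.
For mapping classes acting on smooth moduli spaces, see \cite{Ch,AP}.

\subsection{Cancellation}

The expansion (\ref{aec}) is meant to explain the size of $Z(M,k)$. Its terms
can cancel when $k$ lies in an arithmetic progression, as happens for
$\mathbb{RP}^3$ at odd level. In all the examples known to us, cancellation to
every order means that the partition function is exactly zero. For Seifert
homology spheres more is true, since $Z(M,k)$ can be recovered from the series
$\Phi_c$ by Borel summation \cite{GMP,AHLMSS}.

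Witten \cite{W2} explained how complex flat connections may enter Chern-Simons
theory, and how exponentially small terms arise from them. One may therefore ask
whether such a term can be \emph{all} of the partition function of a closed
manifold, at an integer level and with no Wilson lines. We show that it can.

\subsection{Hyperbolic volume}

The partition function is an invariant at the root of unity $e^{\pi i/r}$. It
grows at most polynomially, because the theory is unitary. For this reason
hyperbolic volume has been sought elsewhere: in Kashaev's link invariant
\cite{Ka}, in the noncompact theory of Andersen and Kashaev \cite{AK}, and at the
root $e^{2\pi i/r}$ proposed by Chen and Yang \cite{CY}. Recent work at that root
includes \cite{MWYY} on fillings of fundamental shadow links, and \cite{KMW} on
closed toroidal manifolds. In our examples a volume appears in the unitary theory
itself, as a rate of decay.

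\subsection{Summary of results}

Let $P$ be a compact hyperbolic tetrahedron whose six dihedral angles are acute
and have the form
\begin{equation}\label{angles}
\al_e=\pi f_e/p,\qquad\text{$p$ and $f_e$ odd},\quad f_e\ge3 .
\end{equation}
Such tetrahedra are dense among the compact acute ones. Let $\ell_e$ be the
length of the edge $e$. Let $G$ be the Gram matrix, whose diagonal entries are
$1$ and whose other entries are the numbers $-\cos\al_e$. In \S\ref{s:mfd} we
associate a closed, oriented, irreducible and aspherical three-manifold $M_P$ to
the data $(p,f_e)$.

\begin{theorem}\label{main}
Let $\delta=\pm1$. As $r=k+2\to\infty$ with $r\equiv\delta\pmod p$,
\begin{equation}\label{mainformula}
|Z(M_P,k)|\;\sim\;
\frac{\exp\bigl(-\frac{\delta}{p}\sum_e f_e\ell_e\bigr)}
{2\sqrt{-\det G}\;\prod_e(2\sinh\ell_e)^{f_e-1}}\;\;
e^{-2r\Vol(P)/\pi}.
\end{equation}
\end{theorem}

For example, let $P$ be regular with dihedral angle $5\pi/13$. The theorem then
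applies to the levels $k\equiv10$ and $k\equiv12\pmod{13}$. As $P$ varies,
$\Vol(P)$ takes a dense set of values in $(0,v_3)$, where $v_3$ is the volume of
the regular ideal tetrahedron.

Along the primes, exponential decay can be made the typical behaviour.

\begin{theorem}\label{primes}
For every $\eta>0$ there are a closed oriented three-manifold $M$ and a constant
$b>0$ with the following properties. For every large prime $r$ we have
$Z(M,r-2)\neq0$. For a set of primes $r$ of relative density at least $1-\eta$ we
have $|Z(M,r-2)|\le e^{-br}$.
\end{theorem}

\begin{cor}\label{resum}
Suppose that $Z(M_P,k)$ has an expansion {\rm(\ref{aec})} with finitely many real
numbers $c$, where the $\Phi_c$ may contain powers of $\log r$. Let $\mathcal S$
be any linear summation method defined on the span of the $\Phi_c$, such as
lateral or median Borel summation. Then for all large $r\equiv\pm1\pmod p$,
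\[
\sum_c e^{2\pi irc}\,(\mathcal S\Phi_c)(r)=0\neq Z(M_P,r-2).
\]
\end{cor}

These results leave open whether an expansion (\ref{aec}) always exists. They
show that it need not give even the order of magnitude of a nonzero partition
function. Our manifolds contain incompressible tori, and the decay does not occur
at every level. We have not found an example which is hyperbolic, or a mapping
torus, or which decays for all large $k$.

The construction combines two ideas. The first is that an exceptional Seifert
fibre of order $p$ behaves like a Wilson line whose colour is the inverse of $p$
modulo $2r$, up to a Gaussian factor. This is implicit in the lens space formulas
of \cite{J1,KM}, and it is an instance of the Galois symmetry of the modular
matrices \cite{CG}. We cancel the Gaussian factors among an \emph{odd} number of
fibres. For $r\equiv\pm1\pmod p$, the resulting Seifert manifold allows only
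colours close to the maximal one.

The second idea is to use six such manifolds to force a quantum $6j$ symbol into
its classically forbidden region. The $6j$ symbol is supplied by a fundamental
shadow link of Costantino and Thurston \cite{CT,Co}. Exponential decay in the
forbidden region goes back to Ponzano and Regge \cite{PR}, and the recursion
method that we use is due to Schulten and Gordon \cite{SG}. Taylor and Woodward
\cite{TW} found the asymptotics of the quantum symbol in the allowed, spherical
region. We need the hyperbolic counterpart of their formula, and prove it in
Proposition \ref{sixj}.

\medskip\noindent{\bf Notation:}
\begin{enumerate}
\item We put $\hbar=\pi/r$ and $[n]=\sin n\hbar/\sin\hbar$. A \emph{colour} is
the dimension $n\in\{1,\dots,r-1\}$ of an irreducible representation. The trivial
colour is $n=1$.
\item $S_{mn}=\sqrt{2/r}\,\sin(mn\hbar)$. The normalization is
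$Z(S^1\times S^2,k)=1$ and $Z(S^3,k)=S_{11}$.
\item The symbol $\doteq$ denotes equality up to a factor of modulus one which is
independent of all colours. It absorbs the dependence on the framing of the
three-manifold.
\end{enumerate}

The article is arranged as follows. In \S\ref{s:seif} we compute the vector
associated to our Seifert manifolds. In \S\ref{s:mfd} we define $M_P$ and express
its partition function as a finite sum of nonnegative terms. The asymptotics of
the $6j$ symbol are found in \S\ref{s:sixj}, and the three results above are
proved in \S\ref{s:limit}.

\section{Exceptional fibres as Wilson lines}\label{s:seif}

\subsection{The Hilbert space of the torus}

We recall some standard facts from \cite{RT,KM,Tu}. Let $\mu$ and $\lambda$ be
the meridian and longitude of $D^2\times S^1$. The Hilbert space $V$ of its
boundary has an orthonormal basis $e_1,\dots,e_{r-1}$, where $e_n$ is obtained by
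giving the core the colour $n$. The mapping class group acts projectively on $V$
by unitary operators. Up to phases, the quarter turn acts by $S$ and the twist
about $\mu$ acts by $T={\rm diag}(e^{i\hbar n^2/2})$.

Suppose that a tubular neighbourhood of a framed knot is replaced by a manifold
whose vector in $V$ is $x=\sum x_ne_n$. The effect on the invariant is the same
as that of colouring the knot by $x$. Parallel cores multiply according to the
fusion rule
\begin{equation}\label{fusion}
e_ae_b=\sum_c e_c ,
\end{equation}
where $c$ runs in steps of two from $|a-b|+1$ to $\min(a+b-1,\,2r-1-a-b)$. In
particular
\[
e_{r-1}e_n=e_{r-n},\qquad e_{r-1}^2=e_1 .
\]
If $\hat x=Sx$, the Verlinde formula reads
\begin{equation}\label{verlinde}
\widehat{xy}(m)=\hat x(m)\,\hat y(m)/S_{1m}.
\end{equation}

\subsection{One exceptional fibre}

For coprime integers $p$ and $q$, let $\omega_{p,q}\in V$ be the vector of the
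solid torus in which $p\mu+q\lambda$ bounds a disc. It is the image of $e_1$
under a mapping class, so it is a unit vector.

\begin{lemma}\label{one}
Suppose that $p$ is coprime to $2r$, and let $p\bar p\equiv1\pmod{4r}$. Then
\[
\hat\omega_{p,q}(m)\doteq e^{-i\hbar q\bar p\,m^2/2}\,S_{\bar p\,m}.
\]
\end{lemma}

\begin{proof}
We use the Weyl operators on the torus, as in \cite{GU}. Identify $V$ with the
odd functions on $\ZZ/2r$. On the space of all functions on $\ZZ/2r$, define
\[
(W_{a,b}\,x)(n)=e^{i\hbar b(n-a/2)}\,x(n-a),
\]
\[
(Fx)(m)=(2r)^{-1/2}\sum_n e^{i\hbar mn}\,x(n).
\]
On odd functions $F=iS$. A direct calculation gives
\[
TW_{a,b}T^{-1}=W_{a,a+b},\qquad FW_{a,b}F^{-1}=W_{-b,a}.
\]
The operators $C_{a,b}=W_{a,b}+W_{-a,-b}$ preserve $V$. By the last two
identities, the mapping class group permutes them as it permutes the curves
$a\lambda+b\mu$. (Here we fix the orientation of $\mu$. The other choice changes
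the sign of every $q$, which does not affect Proposition \ref{seifert}.)

Now $C_{0,1}e_n=2\cos(n\hbar)\,e_n$, so this operator has simple spectrum. Hence
$\hat\omega_{p,q}$ is, up to a phase, the unique unit vector of $V$ on which
$C_{-p,q}$ acts by $2\cos\hbar$. Explicitly,
\[
(C_{-p,q}\,x)(m)=e^{i\hbar q(m+p/2)}\,x(m+p)+e^{-i\hbar q(m-p/2)}\,x(m-p).
\]
Let $x(m)=e^{-i\hbar q\bar p\,m^2/2}S_{\bar p\,m}$. This is an odd function on
$\ZZ/2r$, and it defines a unit vector of $V$. Since
\[
\bar p\,(m\pm p)^2\equiv\bar p\,m^2\pm2m+p\pmod{4r},
\]
we obtain
\begin{align*}
(C_{-p,q}\,x)(m)&=\sqrt{2/r}\;e^{-i\hbar q\bar p\,m^2/2}
\bigl(\sin(\bar pm+1)\hbar+\sin(\bar pm-1)\hbar\bigr)\\
&=2\cos\hbar\;x(m).\qedhere
\end{align*}
\end{proof}

\subsection{A Seifert manifold which excludes the small colours}

Let $p$ and $f$ be odd, with $3\le f<p/2$. Let $q_1,\dots,q_f$ be the list
$1,1,-2$ followed by $(f-3)/2$ pairs $1,-1$. Each $q_j$ is coprime to $p$, and
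$\sum q_j=0$.

Take $f$ parallel cores of $D^2\times S^1$, and perform surgery on the $j$th core
along the slope $p\mu+q_j\lambda$. Call the result $N_{p,f}$. It is Seifert
fibred over a disc with $f$ exceptional fibres of order $p$, and its boundary is
that of $D^2\times S^1$.

\begin{prop}\label{seifert}
Let $r$ be coprime to $p$. Let $s$ be the unique colour with
$ps\equiv\pm1\pmod{2r}$; it is odd.
\begin{enumerate}
\item The vector of $N_{p,f}$ is $\doteq e_s^{\,f}$.
\item Suppose that $r\equiv\delta\pmod p$ with $\delta=\pm1$, and put
\[
t=(r-\delta)/p,\qquad m=f(t-1)+1 .
\]
Then $r-m$ is odd, and
\[
e_s^{\,f}=\sum_{0\le i<m/2}\nu_i\;e_{r-m+2i}.
\]
The coefficients satisfy $0\le\nu_i\le\binom{i+f-1}{f-1}$, and
$\nu_i=\binom{i+f-2}{f-2}$ for $i<t$.
\end{enumerate}
\end{prop}

\begin{proof}
The vector of $N_{p,f}$ is $\doteq\prod_j\omega_{p,q_j}$. Apply (\ref{verlinde})
and Lemma \ref{one}. The Gaussian factors cancel because $\sum q_j=0$, and
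$S_{\bar p\,n}=\pm S_{sn}$ with a sign independent of $n$. This proves (1).

In case (2) we have $p(r-t)=(p-1)r+\delta$, so $s=r-t$. As $f$ is odd,
\[
e_s^{\,f}=e_{r-1}^{\,f}\,e_t^{\,f}=e_{r-1}\,e_t^{\,f}.
\]
Since $m<r/2$, the product $e_t^{\,f}$ is given by the classical Clebsch-Gordan
rule. Thus $e_t^{\,f}=\sum\nu_i\,e_{m-2i}$, where $\nu_i$ is the coefficient of
$x^i$ in
\[
(1-x)(1+x+\dots+x^{t-1})^f .
\]
This gives the formula and the assertions about $\nu_i$. Finally
$m\equiv t\equiv r+1\pmod2$.
\end{proof}

\begin{rem}
In case (2), only colours greater than $r(1-f/p)$ occur. It is essential that $f$
is odd, since an even power of $e_s$ contains the trivial colour.
\end{rem}

\section{The manifolds $M_P$}\label{s:mfd}

\subsection{The double of a tetrahedral graph}

Let $\Gamma\subset S^2\subset S^3$ be the edge graph of a tetrahedron, framed by
the sphere. Remove a small open ball around each vertex. This leaves a manifold
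$B$ containing six framed arcs. Its double is $Y=\#^3(S^1\times S^2)$, and the
arcs double to a framed link $L\subset Y$ with one component $L_e$ for each edge
$e$.

We only use colourings $n=(n_e)$ in which every $n_e$ is odd. Such a colouring is
\emph{admissible} if, at each vertex, the three colours satisfy the strict
triangle inequalities and have sum less than $2r$.

Let $R(n)$ be the absolute value of the symmetrically normalized quantum $6j$
symbol, with $R(n)=0$ if $n$ is not admissible. It is given by Racah's formula
\cite{KR}. Put $a_e=n_e-1$. Let $T_v$ be half the sum of the $a_e$ at the vertex
$v$, and let $Q_1,Q_2,Q_3$ be the half sums around the three quadrilaterals. Then
\begin{equation}\label{racah}
R(n)=\prod_v\Bigl(\frac{\prod_{e\ni v}[T_v-a_e]!}{[T_v+1]!}\Bigr)^{1/2}
\;\Bigl|\sum_z\frac{(-1)^z\,[z+1]!}{\prod_v[z-T_v]!\,\prod_j[Q_j-z]!}\Bigr|,
\end{equation}
where $\max T_v\le z\le\min(Q_1,Q_2,Q_3,r-2)$.

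The following formula is well known; compare \cite{Co}.

\begin{lemma}\label{double}
The invariant of $Y$, with $L$ coloured by $n$, is $\doteq S_{11}^{-2}R(n)^2$.
\end{lemma}

\begin{proof}
The invariant of a double is the squared norm of the vector of one half. The
Hilbert space of $\partial B$ is zero unless $n$ is admissible. In that case it
is spanned by the vector $y$ of four balls, each containing a trivalent vertex.

We have $\|y\|^2=S_{11}^4\prod_v|\Theta_v|$, where $\Theta_v$ is the value of the
theta graph with the colours at $v$. The inner product of $y$ with the vector of
$B$ is $\doteq S_{11}\langle\Gamma\rangle$, where $\langle\Gamma\rangle$ is the
value of the coloured graph. The result follows from
$R(n)^2=|\langle\Gamma\rangle|^2/\prod_v|\Theta_v|$.
\end{proof}

\subsection{Definition and exact formula}

Let $P$ be as in (\ref{angles}). Its angles are acute, so $f_e<p/2$. We define
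$M_P$ by replacing the framed tubular neighbourhood of each $L_e$ by
$N_{p,f_e}$.

The exterior of $L$ is a fundamental shadow link complement, so it is hyperbolic
of finite volume \cite{CT}. Each $N_{p,f_e}$ is irreducible with incompressible
boundary. Hence $M_P$ is irreducible and Haken, and in particular aspherical.

Proposition \ref{seifert} and Lemma \ref{double} give the following.

\begin{prop}\label{exact}
Let $r$ be coprime to $p$, and let $N_e(n)\ge0$ be the coefficient of $e_n$ in
$e_s^{\,f_e}$. Then
\[
|Z(M_P,k)|=S_{11}^{-2}\sum_n\,\prod_eN_e(n_e)\;R(n)^2 ,
\]
where the sum is over all odd colourings. \hfill$\square$
\end{prop}

The terms of this sum are nonnegative. All the cancellation has already taken
place inside the Seifert pieces.

\section{The large $k$ limit of the $6j$ symbol}\label{s:sixj}

\subsection{Acute hyperbolic tetrahedra}

For $\al\in(0,\pi/2)^6$, let $G(\al)$ be the Gram matrix. Put
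\[
\theta_e=\pi-\al_e,\qquad\eps_v=\sum_{e\ni v}\al_e-\pi .
\]
The principal minor of $G$ belonging to the three faces at $v$ is
\begin{equation}\label{minor}
g_v=4\sin(\eps_v/2)\prod_{e\ni v}\sin(\al_e-\eps_v/2).
\end{equation}

Fix an edge $e$ with ends $v$ and $v'$, and let $e'$ be the opposite edge. Number
the other edges so that $1,2$ meet at $v$, and $3,4$ meet at $v'$, while $1,4$
meet at one end of $e'$. Write $c,c',c_1,\dots,c_4$ for the cosines of
$\theta_e,\theta_{e'},\theta_1,\dots,\theta_4$. The cofactor of $G$ belonging to
the pair $v,v'$ is
\[
g_e=c_1c_4+c_2c_3-c\,(c_1c_3+c_2c_4)-(1-c^2)\,c' .
\]
It is positive, because all six cosines are negative. Jacobi's identity gives
\begin{equation}\label{jacobi}
g_e^2-g_vg_{v'}=-\det G\,\sin^2\theta_e .
\end{equation}

Let $\Omega$ be the set of $\al\in(0,\pi/2)^6$ with all $\eps_v\ge0$ and
$\det G<0$. Let $\Omega^\circ$ be the open subset on which all $\eps_v>0$. We use
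the following classical facts \cite{AVS}.
\begin{itemize}
\item $\Omega$ parametrizes the acute hyperbolic tetrahedra of finite volume. The
vertex $v$ is ideal exactly when $\eps_v=0$.
\item The function $\Vol$ is continuous on $\Omega$.
\item On $\Omega^\circ$ we have the length formula and Schl\"afli's formula,
\begin{equation}\label{schlafli}
\cosh\ell_e=\frac{g_e}{\sqrt{g_vg_{v'}}},\qquad
\frac{\partial\Vol}{\partial\al_e}=-\frac{\ell_e}{2}.
\end{equation}
\end{itemize}

We say that $\al'$ lies \emph{below} $\al$ if $\al'_e\le\al_e$ for all $e$ and
$\eps_v(\al')\ge0$ for all $v$. A set is \emph{saturated} if it contains every
point lying below one of its points.

\begin{lemma}\label{region}
The set $\Omega$ is saturated, and the points lying below a compact subset of
$\Omega$ form a compact saturated set. Every point of $\Omega^\circ$ is joined, by
a piecewise linear path in $\Omega^\circ$, to a point all of whose coordinates
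equal one number greater than $\pi/3$.
\end{lemma}

\begin{proof}
Let $\al'$ lie below $\al\in\Omega$. Its coordinates are positive, since the
angles are acute and $\eps_v(\al')\ge0$. If some $\eps_v(\al')=0$, then
$\det G(\al')<0$ by (\ref{minor}) and (\ref{jacobi}).

Otherwise $G(\al')$ has a positive definite principal $3\times3$ block, so it has
at least three positive eigenvalues. By the Perron-Frobenius theorem, the least
eigenvalue of $G$ is an increasing function of the angles. It is negative at
$\al$, hence also at $\al'$, and again $\det G(\al')<0$. This proves that $\Omega$
is saturated, and the statement about compact sets follows.

Given $\al\in\Omega^\circ$, scale it down until some $\eps_v$ vanishes. Then follow
the straight line to $(\pi/3,\dots,\pi/3)$. On this line that $\eps_v$ remains zero
and the others remain nonnegative, so the whole path lies in $\Omega$.
Multiplying the path by a constant slightly greater than $1$ moves it into
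$\Omega^\circ$, and the new starting point is joined to $\al$ by a short segment.
\end{proof}

To an odd colouring $n$ we associate the angles and integers
\[
\al_e(n)=\pi-n_e\hbar,\qquad\eps_v(\al(n))=(2j_v+1)\hbar .
\]
If these angles are acute, the triangle inequalities hold automatically. In that
case $n$ is admissible exactly when all $j_v\ge0$. The aim of this section is the
following result.

\begin{prop}\label{sixj}
Let $n=n(r)$ be odd colourings such that $\al(n)$ converges to a point of
$\Omega^\circ$. Then
\[
R(n)^2\sim\frac{\pi^2}{r^3\sqrt{-\det G(\al(n))}}\;e^{-2\Vol(\al(n))/\hbar}.
\]
\end{prop}

\subsection{The recursion relation}

Fix the colours of all edges other than $e$, and let the colour $n_e=l$ vary. Put
$\theta=l\hbar$. The numbers
\[
u_l=\pm\sqrt{[l]\,[n_{e'}]}\;R(n)
\]
form a column of the orthogonal fusion matrix of the four-punctured sphere. With
a suitable choice of signs they satisfy
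\begin{equation}\label{rec}
a_l\,u_{l+2}+b_l\,u_l+a_{l-2}\,u_{l-2}=2c'\,u_l ,
\end{equation}
where $a_l\ge0$ and
\begin{gather*}
a_l^2=\frac{(g_vg_{v'})(\theta+\hbar)}
{\sin\theta\,\sin^2(\theta+\hbar)\,\sin(\theta+2\hbar)},\\[2pt]
b_l=2\,\frac{(c_1c_4+c_2c_3)\cos\hbar-(c_1c_3+c_2c_4)\cos\theta}
{\cos^2\hbar-\cos^2\theta}.
\end{gather*}
Here $g_v$ and $g_{v'}$ are regarded as functions of $\theta_e$. Relation
(\ref{rec}) is the three term recursion of the $q$-Racah polynomials
\cite{AW,KR}. Equivalently, it is the matrix of a curve operator on the
four-punctured sphere; see \cite{TW,MP}. Note that $a_l=0$ at the largest
admissible value of $l$.

\begin{lemma}\label{step}
Let $\calk\subset\Omega$ be compact and saturated. For large $r$, we have
$R(n)\neq0$ whenever $\al(n)\in\calk$. Suppose further that $n^+$ is obtained from
$n$ by adding $2$ to $n_e$, and that $n^+$ is admissible. Let $\bar\al$ be the
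midpoint of $\al(n)$ and $\al(n^+)$. Then, uniformly on $\calk$,
\begin{equation}\label{ratio}
\frac{R(n^+)}{R(n)}=e^{-\ell_e(\bar\al)}
\Bigl(\frac{\det G(\al(n))}{\det G(\al(n^+))}\Bigr)^{1/4}
\bigl(1+O(\hbar^2)\bigr).
\end{equation}
In particular, this ratio is bounded by a constant less than $1$ which depends
only on $\calk$.
\end{lemma}

\begin{proof}
Define functions of $\theta=\theta_e$, with the other five angles as parameters,
by
\[
d=\frac{2g_e}{\sin^2\theta},\qquad
A^2=\frac{g_vg_{v'}}{\sin^4\theta},\qquad
w=\frac{2\sqrt{-\det G}}{\sin\theta},\qquad
D_\pm=\frac{d\pm w}{2}.
\]
By (\ref{jacobi}) we have $w^2=d^2-4A^2$, so $D_+D_-=A^2$. All these functions are
smooth in a neighbourhood of $\calk$, where $w$ and $D_+$ are positive. By
(\ref{schlafli}),
\[
e^{-\ell_e}=A/D_+\quad\text{on }\Omega^\circ .
\]
Moreover $A^2/D_+^2=D_-/D_+\le\kappa$ on $\calk$, for some $\kappa<1$.

Put $d_l=b_l-2c'$ and $y_l=(-1)^{(l-1)/2}u_l$. Then (\ref{rec}) becomes
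\[
d_l\,y_l=a_l\,y_{l+2}+a_{l-2}\,y_{l-2},
\]
and the coefficients satisfy
\[
d_l=d(\theta)+O(\hbar^2),\qquad
a_l^2=A^2(\theta+\hbar)\bigl(1+O(\hbar^2)\bigr).
\]
Let $l_*$ be the largest admissible value of $l$. Since $\calk$ is saturated, all
the colourings with $n_e\le l\le l_*$ have their angles in $\calk$. We have
$y_{l_*}\neq0$, for otherwise the recursion would make the unit vector $u$ vanish.
The quotients $E_l=a_{l-2}\,y_{l-2}/y_l$ satisfy
\[
E_{l_*}=d_{l_*},\qquad E_l=d_l-a_l^2/E_{l+2}.
\]

We compare them with
\[
\tilde E_l=D_+(\theta-\hbar)\,\bigl(w(\theta)/w(\theta-2\hbar)\bigr)^{1/2}.
\]
Taylor's formula gives
\begin{align*}
\tilde E_l+a_l^2/\tilde E_{l+2}
&=(D_+-\hbar D_+')\Bigl(1+\hbar\frac{w'}{w}\Bigr)
+(D_-+\hbar D_-')\Bigl(1-\hbar\frac{w'}{w}\Bigr)+O(\hbar^2)\\
&=d_l+O(\hbar^2),
\end{align*}
because $D_++D_-=d$ and $D_+-D_-=w$. Let $C_0\hbar^2$ be a bound for the last error
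term. Since $a_{l_*}=0$, we have $|E_{l_*}-\tilde E_{l_*}|\le C_0\hbar^2$.

Choose $\kappa<\kappa_1<1$ and put $C=C_0/(1-\kappa_1)$. Suppose that
$|E_{l+2}-\tilde E_{l+2}|\le C\hbar^2$. If $r$ is large, then $E_{l+2}>0$ and
$a_l^2/(E_{l+2}\tilde E_{l+2})\le\kappa_1$. Hence
\[
|E_l-\tilde E_l|\le\kappa_1C\hbar^2+C_0\hbar^2=C\hbar^2 .
\]
By descending induction, all the $E_l$ are positive and equal to
$\tilde E_l+O(\hbar^2)$, and none of the $y_l$ vanishes. Therefore
\[
\frac{y_{l+2}}{y_l}=\frac{a_l}{E_{l+2}}
=\frac{A(\theta+\hbar)}{D_+(\theta+\hbar)}
\Bigl(\frac{w(\theta)}{w(\theta+2\hbar)}\Bigr)^{1/2}\bigl(1+O(\hbar^2)\bigr).
\]
To pass from $y$ to $R$ we multiply by $(\sin\theta/\sin(\theta+2\hbar))^{1/2}$.
Since $w\sin\theta=2\sqrt{-\det G}$, this gives (\ref{ratio}). The last assertion
follows from $A/D_+\le\sqrt\kappa$.
\end{proof}

\subsection{A conserved quantity}

The length $\ell_e$ is singular where a vertex becomes ideal, but the singularity
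is explicit. Put $\lambda_e=\ell_e+\frac12\log(\eps_v\eps_{v'})$. By
(\ref{jacobi}) and (\ref{schlafli}),
\begin{equation}\label{lambda}
e^{\lambda_e}=\frac{g_e+\sqrt{-\det G}\,\sin\theta_e}
{\sqrt{(g_v/\eps_v)\,(g_{v'}/\eps_{v'})}}.
\end{equation}
It follows from (\ref{minor}) that $\lambda_e$ is smooth in a neighbourhood of
$\Omega$. The continuous function
\[
U=\Vol-\tfrac14\sum_v(\eps_v\log\eps_v-\eps_v)
\]
on $\Omega$ satisfies $\partial U/\partial\al_e=-\lambda_e/2$ on $\Omega^\circ$.
For a colouring $n$ with $\al(n)\in\Omega$, define
\begin{equation}\label{conserved}
K(n)=R(n)\,(-\det G)^{1/4}\,e^{U/\hbar}\,
\prod_v\bigl((2\hbar)^{j_v}\,j_v!\bigr)^{1/2},
\end{equation}
where $G$ and $U$ are evaluated at $\al(n)$.

\begin{lemma}\label{const}
In the situation of Lemma \ref{step}, $K(n^+)/K(n)=1+O(\hbar^2)$.
\end{lemma}

\begin{proof}
In passing from $n$ to $n^+$, the angle $\al_e$ decreases by $2\hbar$. By the
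midpoint rule, $U/\hbar$ increases by $\lambda_e(\bar\al)+O(\hbar^2)$.

The integers $j_v$ and $j_{v'}$ each decrease by $1$, and the other two do not
change. So the product in (\ref{conserved}) is divided by
\[
(2\hbar j_v\cdot2\hbar j_{v'})^{1/2}
=\bigl(\eps_v(\bar\al)\,\eps_{v'}(\bar\al)\bigr)^{1/2}.
\]
Together these two changes contribute the factor
$e^{\ell_e(\bar\al)}(1+O(\hbar^2))$. Now apply (\ref{ratio}).
\end{proof}

\subsection{The regular ideal tetrahedron}

We find the value of $K$ at a colouring where Racah's formula has at most three
terms. Let $j\in\{0,1,2\}$ be such that $3$ divides $r+1+2j$. Let $n^*$ be the
colouring in which every edge has the colour $r-(r+1+2j)/3$. This colour is odd,
every $j_v$ equals $j$, and
\[
\al_e(n^*)=\frac\pi3+\frac{(2j+1)\hbar}{3}.
\]

\begin{lemma}\label{base}
$K(n^*)\sim\pi\,r^{-1/2}$.
\end{lemma}

\begin{proof}
Write $\langle m\rangle=\prod_{i=1}^m2\sin(i\hbar)$, so that
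$[m]!=\langle m\rangle/(2\sin\hbar)^m$. We have
\[
\langle r-1\rangle=r,\qquad
\langle r-1-j\rangle=r/\langle j\rangle,\qquad
\langle j\rangle\sim(2\hbar)^j\,j! .
\]
Stirling's formula, in the form $m!\sim\sqrt{2\pi}\,((m+\frac12)/e)^{m+1/2}$,
gives
\begin{equation}\label{stirling}
(2\hbar)^m\,m!\sim\sqrt r\;\exp\frac{\eps\log\eps-\eps}{2\hbar},\qquad
\eps=(2m+1)\hbar,\quad m\to\infty .
\end{equation}
Applying the midpoint rule to the smooth function $\log(\sin x/x)$, we deduce
that
\begin{equation}\label{lob}
\langle m\rangle\sim\sqrt r\;e^{-\Lambda((m+1/2)\hbar)/\hbar}
\qquad\text{when }m/r\to1/3 .
\end{equation}
Here $\Lambda(x)=-\int_0^x\log|2\sin y|\,dy$, and $v_3=3\Lambda(\pi/3)$.

In (\ref{racah}) all the $a_e$ are equal to $2m$, where $3m=r-2-j$. Thus $T_v=3m$,
each $Q$ equals $4m$, and $z$ runs from $r-2-j$ to $r-2$. The ratio of the term
$z+1$ to the term $z$ has absolute value
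\[
[z+2]\,[4m-z]^3\big/[z+1-3m]^4 ,
\]
which is of order $r^3$. So the last term dominates. The powers of $2\sin\hbar$ in
(\ref{racah}) add up to $1$, and we find
\[
R(n^*)\sim2\hbar\cdot\frac{\langle m\rangle^6}{\langle r-1-j\rangle^2}\cdot
\frac{\langle r-1\rangle}{\langle j\rangle^4\,\langle m-j\rangle^3}.
\]
Since $\langle m\rangle/\langle m-j\rangle\to3^{j/2}$, this gives
\[
R(n^*)\,\langle j\rangle^2\sim\frac{2\hbar}{r}\;3^{3j/2}\,\langle m\rangle^3 .
\]
Now $(m+\frac12)\hbar=\pi/3-(2j+1)\hbar/6$ and $\Lambda'(\pi/3)=-\frac12\log3$.
Hence (\ref{lob}) gives
$\langle m\rangle^3\sim r^{3/2}\,3^{-(2j+1)/4}\,e^{-v_3/\hbar}$, and so
\begin{equation}\label{b1}
R(n^*)\prod_v\bigl((2\hbar)^j\,j!\bigr)^{1/2}
\sim2\pi\,r^{-1/2}\,3^{\,j-1/4}\,e^{-v_3/\hbar}.
\end{equation}

At the point where all the angles are $\pi/3$, we have
\[
U=v_3,\qquad\det G=-\frac{27}{16},\qquad g_e=\frac98,\qquad
\frac{g_v}{\eps_v}=\frac{3\sqrt3}{4}.
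\]
By (\ref{lambda}), $e^{\lambda_e}=\sqrt3$ there. Each of the six angles of
$\al(n^*)$ exceeds $\pi/3$ by $(2j+1)\hbar/3$. It follows that, at $\al(n^*)$,
\begin{equation}\label{b2}
(-\det G)^{1/4}\,e^{U/\hbar}\sim\frac{3^{3/4}}{2}\;3^{-j-1/2}\,e^{v_3/\hbar}.
\end{equation}
The product of (\ref{b1}) and (\ref{b2}) is $\pi r^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sixj}]
Join the limit of $\al(n)$ to a point $(\al_0,\dots,\al_0)$ with $\al_0>\pi/3$, as
in Lemma \ref{region}. Let $\calk$ be the set of points lying below a compact
neighbourhood of this path in $\Omega^\circ$. It is compact and saturated, and it
contains the cube $[\pi/3,\al_0]^6$.

For large $r$ we can pass from $n$ to $n^*$ in $O(r)$ steps, each of which changes
one colour by $2$, while keeping the angles in $\calk$. To do so, first follow the
path and then cross the cube. Lemmas \ref{const} and \ref{base} now give
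\[
K(n)=K(n^*)\bigl(1+O(\hbar)\bigr)\sim\pi r^{-1/2}.
\]
All the $j_v$ tend to infinity for the colourings $n$. By (\ref{stirling}) and the
definition of $U$,
\[
K(n)\sim r\,R(n)\,(-\det G)^{1/4}\,e^{\Vol/\hbar}.
\]
Comparing the two estimates proves the proposition.
\end{proof}

\section{The large $k$ limit of the partition function}\label{s:limit}

\subsection{The levels with $r\equiv\pm1\pmod p$}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\al^P\in\Omega^\circ$ be the angles of $P$, and let $\calk$ be the set of
points lying below $\al^P$. Apply Proposition \ref{seifert}(2) with $f=f_e$, and
call the resulting numbers $m_e$ and $\nu_{e,i}$. The colouring $n^0_e=r-m_e$ has
the angles
\begin{equation}\label{corner}
\al_e(n^0)=m_e\hbar=\al_e^P-\hbar\Bigl(f_e-1+\frac{\delta f_e}{p}\Bigr).
\end{equation}
They are smaller than those of $P$ and converge to them. By Proposition
\ref{exact},
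\[
|Z(M_P,k)|=S_{11}^{-2}\,R(n^0)^2\sum_{i}\;\prod_e\nu_{e,i_e}\;
\frac{R(n^0+2i)^2}{R(n^0)^2},
\]
where $i=(i_e)$ runs over the integer vectors with $0\le i_e<m_e/2$.

If $n^0+2i$ is admissible, so is every odd colouring between it and $n^0$, and all
these colourings have their angles in $\calk$. Lemma \ref{step} therefore gives a
constant $\kappa<1$ such that, for all large $r$ and all $i$,
\[
R(n^0+2i)/R(n^0)\le\kappa^{\sum_e i_e}.
\]
It also shows that for fixed $i$ this quotient tends to
$\exp(-\sum_ei_e\ell_e)$, where the $\ell_e$ are the edge lengths of $P$.

The $\nu_{e,i}$ are bounded by a polynomial in $i$ which does not depend on $r$.
By dominated convergence, the sum tends to
\[
\prod_e\sum_{i\ge0}\binom{i+f_e-2}{f_e-2}e^{-2i\ell_e}
=\prod_e\bigl(1-e^{-2\ell_e}\bigr)^{1-f_e}.
\]

Next, $S_{11}^{-2}\sim r^3/2\pi^2$, so Proposition \ref{sixj} gives
\[
S_{11}^{-2}\,R(n^0)^2\sim\frac{e^{-2\Vol(\al(n^0))/\hbar}}{2\sqrt{-\det G}}.
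\]
By (\ref{corner}) and Schl\"afli's formula,
\[
\frac{2\Vol(\al(n^0))}{\hbar}=\frac{2r\Vol(P)}{\pi}
+\sum_e\ell_e\Bigl(f_e-1+\frac{\delta f_e}{p}\Bigr)+O(\hbar).
\]
We combine the last three formulas, using
$e^{\ell}(1-e^{-2\ell})=2\sinh\ell$, and obtain (\ref{mainformula}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{resum}]
Write $r=\delta+pj$ and collect the terms of (\ref{aec}) according to the value of
$z=e^{2\pi ipc}$. The expansion becomes $\sum_zz^j\,\Psi_z(r)$, where $\Psi_z$ is
the sum of the series $e^{2\pi i\delta c}\Phi_c$ over the corresponding $c$.

Suppose that some $\Psi_z$ is nonzero, and divide by the largest monomial in $r$
and $\log r$ that occurs. By Theorem \ref{main}, a nontrivial sum
$\sum_zb_zz^j$ then tends to zero as $j\to\infty$. This is impossible, since its
mean square is $\sum_z|b_z|^2$. So every $\Psi_z$ vanishes, and by linearity so
does the resummed expression. The partition function is nonzero by
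(\ref{mainformula}).
\end{proof}

\subsection{The other levels}

\begin{lemma}\label{other}
Suppose that all $f_e>p/3$. If $r$ is large, coprime to $p$, and not congruent to
$\pm1$ modulo $p$, then $|Z(M_P,k)|\ge S_{11}^{-2}$.
\end{lemma}

\begin{proof}
The trivial colouring has $R=1$, and the terms in Proposition \ref{exact} are
nonnegative. So it is enough to show that $e_s^{\,f}$ contains $e_1$ for each
$f=f_e$. This is equivalent to showing that $e_s^{\,f-1}$ contains $e_s$.

Let $u=\min(s,r-s)$. Then $e_s^2$ is the sum of the $e_n$ with $n$ odd and
$n\le2u-1$. By (\ref{fusion}), the product $e_ae_b$ contains $e_{a+b-1}$ whenever
$a+b-1\le r-1$. By induction, $e_s^{\,f-1}$ contains every odd colour
$n\le(f-1)(u-1)+1$. We must check that $s$ lies in this range.

This is clear if $u=s$. If $u=r-s$, the required inequality is $fu\ge r+f-2$. The
congruence defining $s$ gives $pu=jr\pm1$, with $j$ odd and positive. We have
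$j\neq1$, because $r\not\equiv\pm1\pmod p$. Thus $fu\ge(3r-1)f/p$. Since $3f>p$,
the inequality holds for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
Regular compact hyperbolic tetrahedra exist for all dihedral angles between
$\pi/3$ and $\arccos(1/3)$. For every large prime $p$, choose an odd $f$ for which
$\pi f/p$ lies in this interval. Let $M(p)$ be the corresponding manifold.

By Theorem \ref{main} and Lemma \ref{other}, $Z(M(p),r-2)\neq0$ for all large
primes $r$. It is also bounded by a power of $r$. This follows from Proposition
\ref{exact}, because $R\le1$ and $\sum_nN_e(n)\le r^f$.

Choose distinct large primes $p_1,\dots,p_N$ such that
\[
\prod_{i=1}^N\Bigl(1-\frac{2}{p_i-1}\Bigr)<\eta .
\]
This is possible because the sum of the reciprocals of the primes diverges. Let
$M$ be the connected sum of the $M(p_i)$. Then
\[
|Z(M,k)|=S_{11}^{1-N}\prod_i|Z(M(p_i),k)| .
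\]
This is nonzero for every large prime $r$, and it is exponentially small whenever
$r\equiv\pm1$ modulo some $p_i$. By Dirichlet's theorem, the primes $r$ with that
property have relative density greater than $1-\eta$.
\end{proof}

\subsection{Interpretation}

\begin{rem}
The following reading of (\ref{mainformula}) is heuristic and was not used above.
The rotations through $2\al_e$ about the edges of $P$ define a flat
$PSL(2,\CC)$ connection on $S^3\setminus\Gamma$, of volume $2\Vol(P)$. Near each
vertex this connection is unitary, so it can be glued to its complex conjugate on
the other half of the exterior of $L$. The holonomy around a meridian has order
dividing $p$, and the connection extends over $N_{p,f_e}$ as an abelian
connection.

One obtains complex flat connections on $M_P$ of volume $\pm4\Vol(P)$. The
exponential in (\ref{mainformula}) is $\exp(-r\cdot4\Vol(P)/2\pi)$, which is the
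size that stationary phase assigns to the decaying ones. No power of $r$ appears,
as one expects of isolated irreducible connections. We have not identified the
constant in (\ref{mainformula}) with a sum of square roots of Reidemeister
torsions.
\end{rem}

\end{document}
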